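\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dd}{\,\mathrm d}

\title[Acceleration, symmetry, zero measure spectrum]{Acceleration and rotation symmetry, and applications to zero measure spectrum of magnetic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a two-dimensional magnetic lattice Hamiltonian with fourfold or sixfold symmetry has spectrum of zero Lebesgue measure wherever its acceleration lies below an explicit threshold. The flux can be any irrational number. As applications, we prove Cantor spectrum of zero measure for symmetric analytic perturbations of Harper's operator, and for Landau bands of magnetic Schr\"odinger operators on $\R^2$ with weak symmetric periodic potentials. This removes the arithmetic condition from the zero measure theorem of Helffer and Sj\"ostrand.
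\end{abstract}

\maketitle

\section{Introduction}

We consider an electron in a periodic planar medium and a constant magnetic field. In the continuum its Hamiltonian is
\begin{align}\label{def:Landau}
\mathcal H=(-i\nabla-A)^2+\lambda V\quad\text{on } L^2(\R^2),\qquad \operatorname{curl}A=B>0,
\end{align}
with periodic $V$. A single band is described by an operator on $\ell^2(\Z^2)$ of the form
\begin{align}\label{def:H}
H=\sum_{r\in\Z^2}h_rW_r,\qquad W_re_s=e^{i\pi\alpha\, r\wedge s}e_{r+s},\qquad h_{-r}=\overline{h_r}.
\end{align}
Here $(e_s)$ is the standard basis, $r\wedge s=r_1s_2-r_2s_1$, and $\alpha$ is the flux. Throughout, $\alpha$ is irrational and $\Sigma$ is the spectrum of $H$.

Harper's operator $H_0$ has $h_r=1$ at the four nearest neighbors of the origin and $h_r=0$ elsewhere. It is a direct integral of critical almost Mathieu operators, and its spectrum is Hofstadter's butterfly \cite{Hof}. That spectrum has zero measure for every irrational $\alpha$, by work of Last \cite{Last} and Avila--Krikorian \cite{AK}.

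However, $H_0$ is only the leading term in the description of a band of \eqref{def:Landau}. The full operator has hopping of infinite range in both directions. One expects the zero measure property to survive as long as the rotation symmetry does, see \cite{Wil,Bel}. Helffer and Sj\"ostrand \cite{HSj1,HSj3} proved this for analytic perturbations of $H_0$, and through them for magnetic Schr\"odinger operators, when \emph{all} partial quotients of $\alpha$ are large. Such $\alpha$ form a null set, which does not contain the golden mean. Our aim is to treat every irrational $\alpha$. We do so by playing a symmetry against Avila's acceleration, which, as in Han and Schlag \cite{HS}, is an exact count.

To state the results, let $|r|:=|r_1|+|r_2|$ and $\|H\|_\eta:=\sum_r|h_r|e^{\eta|r|}$. Let $\tau(a):=\langle ae_0,e_0\rangle$ be the trace per site. If $\|H\|_\eta<\infty$ and $\eps\in\R^2$ satisfies $|\eps|_\infty<\eta$, put $H^\eps:=\sum_rh_re^{\eps\cdot r}W_r$. Whenever $H^\eps-E$ is invertible, the \emph{acceleration} is
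\begin{align}\label{def:kappa}
\kappa(E,\eps):=\nabla_\eps\,\tau\big(\log|H^\eps-E|\big).
\end{align}
It lies in $\Z^2$, see Lemma \ref{lem:index}. For a quasi-periodic Schr\"odinger operator and $\eps=(0,t)$, the function differentiated in \eqref{def:kappa} is the Lyapunov exponent at complex phase, and $\kappa_2$ is the acceleration of \cite{Global}.

Let $\rho$ be one of the two matrices
\begin{align*}
\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \begin{pmatrix}1&-1\\1&0\end{pmatrix},
\end{align*}
of order $m=4$ and $m=6$. They are the rotations of the square and the triangular lattice. We call $H$ \emph{symmetric} if $h_{\rho r}=h_r$ for all $r$. Let $r_*:=(1,0)$, let $\mathcal R$ be its orbit under $\rho$, and put
\begin{align*}
|\eps|_\rho:=\frac12\sum_{r\in\mathcal R}|\eps\cdot r|.
\end{align*}
This equals $|\eps_1|+|\eps_2|$ for $m=4$, and $|\eps_1|+|\eps_2|+|\eps_1+\eps_2|$ for $m=6$. The following is our main theorem.

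\begin{theorem}\label{thm:main}
Let $H$ be symmetric with $\|H\|_\eta<\infty$ for some $\eta>0$. Let $\mathcal E$ be the set of $E\in\R$ for which there is $\eps$, $|\eps|_\infty<\eta$, such that $H^\eps-E$ is invertible and
\begin{align}\label{eq:threshold}
\eps\cdot\kappa(E,\eps)<|\eps|_\rho.
\end{align}
Then $\Sigma\cap\mathcal E$ has Lebesgue measure zero and contains no isolated point of $\Sigma$.
\end{theorem}

The first application is an explicit condition on the coefficients, which does not involve $\alpha$.

\begin{theorem}\label{thm:explicit}
Let $H$ be symmetric, $h_{r_*}\neq0$, and
\begin{align}\label{eq:explicit}
\sum_{r\notin\mathcal R\cup\{0\}}|h_r|e^{2|r|}\leq|h_{r_*}|.
\end{align}
Then for every irrational $\alpha$, $\Sigma$ is a Cantor set of zero Lebesgue measure.
\end{theorem}

Any rate of exponential decay is allowed if the size of the perturbation may depend on $\alpha$.

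\begin{corollary}\label{cor:stable}
For every irrational $\alpha$ and every $\eta>0$ there is $\delta>0$ with the following property. If $H$ is symmetric with $m=4$ and $\|H-H_0\|_\eta<\delta$, then $\Sigma$ is a Cantor set of zero Lebesgue measure.
\end{corollary}

The second application concerns \eqref{def:Landau}. Let $V$ be real and periodic with respect to a square or triangular lattice with cells of area one. Assume that $V$ is invariant under rotation by $2\pi/m$, where $m=4$ or $6$ respectively. Label the reciprocal lattice linearly as $\{k_r\}_{r\in\Z^2}$ so that this rotation sends $k_r$ to $k_{\rho r}$. Write $V=\sum_rV_re^{ik_r\cdot x}$ and assume $\|V\|_*:=\sum_r|V_r|e^{2|r|}<\infty$. For $n\geq0$ let $\mathcal L_n$ be the Laguerre polynomial, and set
\begin{align}\label{def:gamma}
c_r:=V_r\,e^{-\|k_r\|^2/4B}\mathcal L_n\Big(\frac{\|k_r\|^2}{2B}\Big),\qquad
\gamma:=|c_{r_*}|-\sum_{r\notin\mathcal R\cup\{0\}}|c_r|e^{2|r|}.
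\end{align}

\begin{theorem}\label{thm:Landau}
There is an absolute constant $c>0$ such that the following holds. Let $B/2\pi$ be irrational, $\gamma>0$, and $0<|\lambda|\leq cB\gamma\|V\|_*^{-2}$. Then the $n$-th Landau band $\sigma(\mathcal H)\cap(2nB,(2n+2)B)$ is a Cantor set of zero Lebesgue measure.
\end{theorem}

For $V=\cos2\pi x_1+\cos2\pi x_2$ and $n=0$, the hypothesis reads $0<|\lambda|\leq c'Be^{-\pi^2/B}$. For any $V$ as above with $V_{r_*}\neq0$ and any $n$, one has $\gamma>0$ once $B$ is small. To our knowledge, the conclusion was not known for any nonconstant $V$ at golden mean flux, or on a set of fluxes of positive measure. The symmetry matters: strongly anisotropic potentials give Landau bands of positive measure \cite{DSS}.

The proof also yields a statement that needs neither symmetry nor analyticity. Let $v=(v_1,v_2)$ be the asymptotic velocity of $H$, defined in Section \ref{sec:velocity}.

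\begin{theorem}\label{thm:transport}
If $\sum_r|r||h_r|<\infty$, then $|\Sigma|\leq\pi\,\tau(|v_1|+|v_2|)$. Moreover, $|\Sigma|=0$ if and only if $v=0$.
\end{theorem}

\begin{remark}
The zero measure results for all irrational fluxes that we know of concern models which reduce exactly to a Jacobi matrix. Besides \cite{Last,AK}, these include the proofs of Becker, Jitomirskaya and Krasovsky through the chiral gauge \cite{BJK1,BJK2}, which also bound the Hausdorff dimension, and the graphene model of \cite{BHJ}. Cantor spectrum has recently been proved for large classes of one-frequency Schr\"odinger operators \cite{GJY1,GJY2,HSY}. Those operators have nearest neighbor hopping in one direction, so they are symmetric only if they are Harper's operator up to an affine change of energy.
\end{remark}

\begin{remark}
We do not treat all symmetric potentials at all couplings, nor threefold symmetry. For multi-band models, symmetry alone cannot be enough. Indeed, the direct sum of an anisotropic Harper operator and its rotated copy is symmetric, and its spectrum has positive measure. Condition \eqref{eq:threshold} leaves no room for two independent systems of this kind.
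\end{remark}

We now describe the argument. In \cite{HS}, twice the acceleration is shown to be the number of zeros per site of a finite volume determinant in an annulus. For even potentials the zeros come in pairs, and when the acceleration is one, a pigeonhole argument against this sharp count rules out double resonances. In our setting the analogues of the zeros in the annulus are the solutions that lie between two exponential weights, and their number is again exactly twice the acceleration. We compare this number with the number of ballistic channels at the same energy. Each channel carries an integer vector of current, and the rotation groups the channels into orbits. Under \eqref{eq:threshold}, a single orbit already requires more solutions than there are. So there is no channel. On the other hand, the large sieve shows that almost every energy in $\Sigma$ carries a channel.

Several ingredients have a history. Finite-dimensional spaces of solutions for long-range operators are central to \cite{GJYZ,LWYZ}. The asymptotic velocity is used as in \cite{AsK}, and the asymptotic projections are those of \cite{DS}. The integrality of the current is a form of the Landauer formula, see \cite{AJPP}.

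Section \ref{sec:pre} fixes notation and lists the quoted results. Section \ref{sec:count} contains the count of solutions, and Section \ref{sec:current} the quantization of the current. In Section \ref{sec:transport} we prove Theorem \ref{thm:transport}. Theorems \ref{thm:main} and \ref{thm:explicit} and Corollary \ref{cor:stable} are proved in Section \ref{sec:zero}, and Theorem \ref{thm:Landau} in Section \ref{sec:Landau}.

\section{Preliminaries}\label{sec:pre}

Notations: $|I|$ is the Lebesgue measure of $I\subset\R$, and $\T=\R/\Z$. For a finite measure $\mu$ on $\R$, its derivative $\mu'(E)$ exists for a.e.\ $E$ and is the density of the absolutely continuous part. We always assume $C_H:=\sum_r|r||h_r|<\infty$.

\subsection{Trace and fibers}
One has $W_rW_s=e^{i\pi\alpha\,r\wedge s}W_{r+s}$. Let $\mathcal M$ be the von Neumann algebra generated by the $W_r$. Then $\tau$ is a faithful normal trace on $\mathcal M$, and $\|a\|_2:=\tau(a^*a)^{1/2}=\|ae_0\|$. We identify a finitely supported vector $\sum a_re_r$ with the operator $\sum a_rW_r$. The density of states $N(I):=\tau(\one_I(H))$ has support $\Sigma$. The position operators $X_je_s=s_je_s$ satisfy $[X_j,W_r]=r_jW_r$.

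For $\theta\in\T$ define operators on $\ell^2(\Z)$, with standard basis $(\delta_n)$, by
\begin{align}\label{def:fiber}
(W_r)_\theta\,\delta_n:=e^{-2\pi ir_2(\theta+(n+r_1/2)\alpha)}\delta_{n+r_1}.
\end{align}
The map $e_r\mapsto((W_r)_\theta\delta_0)_{\theta}$ is unitary onto $L^2(\T;\ell^2(\Z))$ and takes $W_r$ to $\int^\oplus(W_r)_\theta\dd\theta$. Hence every $a\in\mathcal M$ is a direct integral of operators $a_\theta$. Their matrix elements satisfy
\begin{align}\label{eq:cov}
a_{\theta+\alpha}(l,n)=a_\theta(l+1,n+1)\ \text{ for a.e.\ }\theta,\qquad \tau(a)=\int_\T a_\theta(0,0)\dd\theta.
\end{align}
If $a=\sum a_rW_r$ with summable coefficients, then $a_\theta$ is defined for all $\theta$ and is norm continuous.

Let $\chi$ be the projection of $\ell^2(\Z)$ onto $\ell^2(\Z_{\geq0})$.

\begin{lemma}\label{lem:trace}
Let $a=\sum a_rW_r$ with $\sum|r||a_r|<\infty$, and let $b\in\mathcal M$. Then $[\chi,a_\theta]$ is trace class, uniformly in $\theta$, and
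\begin{align*}
\int_\T\tr\big(b_\theta[\chi,a_\theta]\big)\dd\theta=\tau\big(b\,[X_1,a]\big).
\end{align*}
\end{lemma}
\begin{proof}
It suffices to take $a=W_r$. Then $[\chi,a_\theta]$ is $\operatorname{sgn}(r_1)a_\theta$ restricted to $|r_1|$ consecutive sites. Its trace norm is $|r_1|$, and by \eqref{eq:cov} the integral equals $r_1\tau(bW_r)$.
\end{proof}

\subsection{Asymptotic velocity}\label{sec:velocity}
For $j=1,2$ and $T\neq0$ let
\begin{align*}
J_j:=i[H,X_j]=-i\sum_rr_jh_rW_r,\qquad J_j(t):=e^{itH}J_je^{-itH},\qquad J_j^T:=\frac1T\int_0^TJ_j(t)\dd t.
\end{align*}
By the mean ergodic theorem in the norm $\|\cdot\|_2$, the averages $J_j^T$ have a common limit $v_j$ as $T\to\pm\infty$. Since $\|J_j^T\|\leq C_H$, the convergence is also strong, and $v_j$ is a self-adjoint element of $\mathcal M$ that commutes with $H$. If $b\in\mathcal M$ commutes with $H$, then $\tau(bJ_j)=\tau(bv_j)$.

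\begin{lemma}\label{lem:commute}
The operators $v_1$ and $v_2$ commute.
\end{lemma}
\begin{proof}
On the domain of $X_j$ one has $T^{-1}e^{iTH}X_je^{-iTH}=T^{-1}X_j+J_j^T\to v_j$. Hence the unitary groups generated by the left-hand sides converge strongly to $e^{isv_j}$. For each $T$, the groups for $j=1$ and $j=2$ commute, and so do their limits.
\end{proof}

For a Borel set $\Omega\subset\R^2$ we can therefore define an $\R^2$-valued measure on the energy axis,
\begin{align}\label{def:mu}
\mu_\Omega(I):=\tau\big(\one_I(H)\one_\Omega(v)\,v\big).
\end{align}
It is the current carried by the states with energy in $I$ and velocity in $\Omega$.

\subsection{Change of basis}\label{sec:basis}
For $g\in\mathrm{SL}(2,\Z)$, the unitary $e_s\mapsto e_{gs}$ implements a trace preserving automorphism $\beta_g$ of $\mathcal M$ with $\beta_g(W_r)=W_{gr}$. The operator $H_g:=\beta_g(H)$ is again of the form \eqref{def:H}, and its velocity is $\beta_g(gv)$. Thus
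\begin{align}\label{eq:mu_g}
\mu^{H_g}_{g\Omega}=g\,\mu^H_\Omega,\qquad\text{and}\qquad \mu_{\rho\Omega}=\rho\,\mu_\Omega\ \text{ if $H$ is symmetric}.
\end{align}
Every primitive $\xi\in\Z^2$ is the first row of some $g$. For this $g$,
\begin{align}\label{eq:kappa_g}
(H_g)^{(t,0)}=\beta_g(H^{t\xi}),\qquad \kappa_1^{H_g}(E,(t,0))=\xi\cdot\kappa^H(E,t\xi).
\end{align}

\subsection{Quoted results}
The first is the large sieve inequality.

\begin{lemma}[\cite{MV}]\label{lem:sieve}
Let $x_n\in\T$ be at mutual distance at least $\Delta$. If the frequencies of a trigonometric polynomial $f$ lie among $l$ consecutive integers, then $\sum_n|f(x_n)|^2\leq(l+\Delta^{-1})\int_\T|f|^2$.
\end{lemma}

The second is a case of Pearson's theorem.

\begin{lemma}[{\cite[Theorem XI.7]{RS}}]\label{lem:Pearson}
Let $K$ be bounded and self-adjoint, with $[K,\chi]$ trace class. Then $e^{itK}\chi e^{-itK}P_{\mathrm{ac}}(K)$ converges strongly as $t\to\pm\infty$.
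\end{lemma}

\begin{lemma}[\cite{Eff,ASS}]\label{lem:Effros}
If the difference of two orthogonal projections is trace class, then its trace is an integer.
\end{lemma}

Finally, we use Fatou's theorem: if a finite measure $\mu$ has a finite derivative at $E$, then
\begin{align}\label{eq:Fatou}
\lim_{y\to0^+}y\int\frac{\mathrm d\mu(E')}{(E'-E)^2+y^2}=\pi\mu'(E).
\end{align}

\section{Acceleration via a count of solutions}\label{sec:count}

For an invertible $a=\sum a_rW_r$ with $\sum|r||a_r|<\infty$, put $\kappa_j(a):=\tau(a^{-1}[X_j,a])$. Since $\partial_{\eps_j}H^\eps=[X_j,H^\eps]$, the acceleration \eqref{def:kappa} is the real part of $\kappa(H^\eps-E)$. The next lemma shows that this vector is real.

\begin{lemma}\label{lem:index}
For such $a$ and every $\theta$, the operator $a_\theta$ is invertible, and $\chi a_\theta\chi$ is Fredholm on $\ell^2(\Z_{\geq0})$ with index $-\kappa_1(a)$. In particular, $\kappa(a)\in\Z^2$, and $\kappa$ is locally constant in the norm $\sum(1+|r|)|a_r|$. If $|a_s|>\sum_{r\neq s}|a_r|$, then $a$ is invertible and $\kappa(a)=s$.
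\end{lemma}
\begin{proof}
One has $\|a_\theta^{-1}\|\leq\|a^{-1}\|$ for a.e.\ $\theta$, hence for all $\theta$ by continuity. Modulo the trace class, $\chi a_\theta^{-1}\chi$ is an inverse of $\chi a_\theta\chi$. The trace formula for the index gives
\begin{align*}
\ind(\chi a_\theta\chi)=\tr\big(\chi a_\theta^{-1}(1-\chi)a_\theta\chi\big)-\tr\big(\chi a_\theta(1-\chi)a_\theta^{-1}\chi\big)=-\tr\big(a_\theta^{-1}[\chi,a_\theta]\big).
\end{align*}
The left-hand side does not depend on $\theta$. Integrating and using Lemma \ref{lem:trace}, we find that it equals $-\kappa_1(a)$. A change of basis shows $\kappa_2(a)\in\Z$. Being continuous and integer valued, $\kappa$ is locally constant. For the last claim, scale the coefficients with $r\neq s$ down to zero.
\end{proof}

The following is an analogue of the zero count of \cite{HS}.

\begin{theorem}\label{thm:count}
Let $t>0$ and $\sum|r||h_r|e^{t|r_1|}<\infty$. Let $E\in\R$ be such that $a:=H^{(t,0)}-E$ is invertible. Then for every $\theta$,
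\begin{align*}
\dim\Big\{\psi:\ H_\theta\psi=E\psi,\ \ \sum_ne^{-2t|n|}|\psi_n|^2<\infty\Big\}=2\kappa_1(a).
\end{align*}
\end{theorem}
\begin{proof}
Let $X\delta_n=n\delta_n$, so that $a_\theta=e^{tX}(H_\theta-E)e^{-tX}$ and $a_\theta^*=e^{-tX}(H_\theta-E)e^{tX}$. The space in question is isomorphic to the kernel of the bounded operator
\begin{align*}
Q:=e^{-t|X|}(H_\theta-E)e^{t|X|}.
\end{align*}
The blocks of $Q$ that connect the two half-lines have trace norm at most $\sum|r_1||h_r|e^{t|r_1|}$. Therefore
\begin{align*}
Q=\chi a_\theta^*\chi+(1-\chi)a_\theta(1-\chi)+\text{compact}.
\end{align*}
The first block has index $-\ind(\chi a_\theta\chi)$. So does the second, because $a_\theta$ is invertible and commutes with $\chi$ modulo compact operators. By Lemma \ref{lem:index}, $\ind Q=2\kappa_1(a)$.

It remains to see that $Q^*$ is injective. If $Q^*\phi=0$, then $\psi:=e^{-t|X|}\phi$ solves $H_\theta\psi=E\psi$. Hence $e^{tX}\psi$ is an $\ell^2$ vector in the kernel of $a_\theta$, and $\phi=0$.
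\end{proof}

\begin{remark}
For a periodic operator, this space is spanned by generalized Floquet solutions, one for each zero of the Floquet determinant in an annulus. The theorem then reduces to Jensen's formula on that annulus.
\end{remark}

\section{Quantization of the current}\label{sec:current}

\begin{theorem}\label{thm:current}
\begin{enumerate}
\item[(a)] For every Borel set $\Omega\subset\R^2$, one has $\mathrm d\mu_\Omega=\frac1{2\pi}F_\Omega(E)\dd E$ with $F_\Omega(E)\in\Z^2$.
\item[(b)] Let $\|H\|_\eta<\infty$, let $\xi\in\Z^2$ be primitive, and let $\Omega_1,\dots,\Omega_m$ be disjoint Borel sets. For a.e.\ $E$, the inequality
\begin{align}\label{eq:pigeon}
\sum_{i=1}^m|\xi\cdot F_{\Omega_i}(E)|\leq2\,\xi\cdot\kappa(E,t\xi)
\end{align}
holds for all $t>0$ such that $|t\xi|_\infty<\eta$ and $H^{t\xi}-E$ is invertible.
\end{enumerate}
\end{theorem}

By \eqref{eq:mu_g} and \eqref{eq:kappa_g}, it is enough to prove (a) for the first coordinate, and (b) for $\xi=(1,0)$ and all $t$ that satisfy the hypotheses of Theorem \ref{thm:count}. Put
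\begin{align*}
p:=\one_\Omega(v),\qquad \mathsf j_\theta:=i[H_\theta,\chi],\qquad \nu_\theta(I):=\tr\big(p_\theta\one_I(H_\theta)\,\mathsf j_\theta\big).
\end{align*}

\begin{lemma}\label{lem:ergodic}
For a.e.\ $\theta$, the measure $\nu_\theta$ is the first coordinate of $\mu_\Omega$.
\end{lemma}
\begin{proof}
Fix an interval $I$ with rational endpoints. The operator $b:=p\one_I(H)$ commutes with $H$. By \eqref{eq:cov}, replacing $\theta$ with $\theta+\alpha$ in $\nu_\theta(I)$ has the same effect as subtracting from $\chi$ the projection $\Pi_0$ onto $\delta_0$. Since $\tr(b_\theta[H_\theta,\Pi_0])=0$, the function $\nu_\theta(I)$ is invariant under the irrational rotation. Hence it is a.e.\ equal to its mean. By Lemma \ref{lem:trace}, the mean is $\tau(bJ_1)=\tau(bv_1)$.
\end{proof}

We now fix $\theta$ in a set of full measure on which Lemma \ref{lem:ergodic} holds for the finitely many sets $\Omega$ considered. We also require that $p_\theta=\one_\Omega(v_\theta)$, that $v_\theta$ commutes with $H_\theta$, and that $(J_j^{\pm T})_\theta\to(v_j)_\theta$ strongly along some sequence $T\to\infty$. Write $K:=H_\theta$ and drop $\theta$ from the remaining notation. Since $\mathsf j$ is self-adjoint and trace class,
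\begin{align*}
\mathsf j=\sum_k\lambda_k\langle\,\cdot\,,f_k\rangle f_k,\qquad\sum_k|\lambda_k|<\infty,
\end{align*}
with orthonormal $f_k$.

\begin{lemma}\label{lem:singular}
Let $\Pi$ be an orthogonal projection that commutes with $K$ and has range in the singular subspace of $K$. Then $\tr(\Pi\mathsf j)=0$.
\end{lemma}
\begin{proof}
Fix $l\in\N$ and $s>0$. The spectral measures of $\Pi f_1,\dots,\Pi f_l$ are carried by disjoint open intervals $I_i$ with $\sum|I_i|<s$. Let $Q_i$ be the projection onto the span of the vectors $\one_{I_i}(K)\Pi f_k$, $k\leq l$, and let $Q:=\sum_iQ_i\leq\Pi$. Then $(\Pi-Q)f_k=0$ for $k\leq l$, so
\begin{align*}
|\tr((\Pi-Q)\mathsf j)|\leq\sum_{k>l}|\lambda_k|.
\end{align*}
If $\phi$ is a unit vector in the range of $Q_i$ and $E_i\in I_i$, then $|\langle\mathsf j\phi,\phi\rangle|=|\langle[K-E_i,\chi]\phi,\phi\rangle|\leq2|I_i|$. Hence $|\tr(Q\mathsf j)|\leq2ls$. Let $s\to0$, and then $l\to\infty$.
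\end{proof}

Represent the absolutely continuous subspace as $\mathfrak H=\int^\oplus\mathfrak h_E\dd E$, with $K$ acting as multiplication by $E$. We write $f(E)$ for the fibers of $P_{\mathrm{ac}}f$, and $b(E)$ for the fibers of an operator $b$ that commutes with $K$. Define
\begin{align*}
\mathsf j(E):=\sum_k\lambda_k\langle\,\cdot\,,f_k(E)\rangle f_k(E).
\end{align*}
This is trace class for a.e.\ $E$, with integrable trace norm. Lemma \ref{lem:singular}, applied to $\Pi=p\one_I(K)(1-P_{\mathrm{ac}})$, gives
\begin{align}\label{eq:nu_density}
\nu(I)=\sum_k\lambda_k\big\langle p\one_I(K)P_{\mathrm{ac}}f_k,f_k\big\rangle=\int_I\tr\big(p(E)\mathsf j(E)\big)\dd E.
\end{align}
Let $\chi(t):=e^{itK}\chi e^{-itK}$. By Lemma \ref{lem:Pearson}, it has strong limits $P_\pm$ on $\mathfrak H$ as $t\to\pm\infty$. They commute with $K$, so they map $\mathfrak H$ to itself, and they are orthogonal projections.

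\begin{lemma}\label{lem:Landauer}
For a.e.\ $E$, one has $2\pi\mathsf j(E)=P_+(E)-P_-(E)$, and $p(E)$ commutes with $P_\pm(E)$.
\end{lemma}
\begin{proof}
Let $\phi,\psi\in\mathfrak H$ have bounded fibers. Since $\chi'(t)=e^{itK}\mathsf je^{-itK}$, Plancherel's theorem gives
\begin{align*}
\langle(P_+-P_-)\phi,\psi\rangle=\sum_k\lambda_k\int_\R\langle e^{-itK}\phi,f_k\rangle\langle f_k,e^{-itK}\psi\rangle\dd t
=2\pi\int\langle\mathsf j(E)\phi(E),\psi(E)\rangle\dd E.
\end{align*}
The sum converges absolutely, because the $L^2(\mathrm dE)$ norm of $\langle\phi(E),f_k(E)\rangle$ is at most $\sup_E\|\phi(E)\|$, and likewise for $\psi$. This proves the first claim.

For the second, note that $[J_j,\chi]$ is compact. Hence $[J_j(t),\chi(t)]\to0$ strongly on $\mathfrak H$. For $\phi,\psi\in\mathfrak H$ it follows that
\begin{align*}
\langle J_j(t)P_\pm\phi,\psi\rangle-\langle J_j(t)\phi,P_\pm\psi\rangle\to0\qquad\text{as }t\to\pm\infty.
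\end{align*}
Averaging in $t$ shows that $v_1$ and $v_2$ commute with $P_\pm$ on $\mathfrak H$. Then so does $p=\one_\Omega(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:current}]
By Lemma \ref{lem:ergodic}, \eqref{eq:nu_density} and Lemma \ref{lem:Landauer}, the first coordinate of $2\pi\mu_\Omega$ has density
\begin{align*}
\tr\big(p(E)P_+(E)-p(E)P_-(E)\big).
\end{align*}
Both terms are orthogonal projections, so this is an integer by Lemma \ref{lem:Effros}. This proves (a).

The integer is at most $\operatorname{rank}p(E)$ in absolute value. Disjoint sets $\Omega_i$ give mutually orthogonal projections. Hence the left-hand side of \eqref{eq:pigeon} is at most $\dim\mathfrak h_E$.

For a.e.\ $E$, the vectors $\delta_n(E)$ span a dense subspace of $\mathfrak h_E$, and they satisfy
\begin{align*}
\sum_n\frac{\|\delta_n(E)\|^2}{1+n^2}<\infty,\qquad E\,\delta_n(E)=\sum_lK(l,n)\,\delta_l(E).
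\end{align*}
Therefore $f\mapsto(\langle f,\delta_n(E)\rangle)_{n\in\Z}$ maps $\mathfrak h_E$ injectively into the polynomially bounded solutions of $K\psi=E\psi$. By Theorem \ref{thm:count}, $\dim\mathfrak h_E\leq2\kappa_1(E,(t,0))$. This proves (b).
\end{proof}

\section{Transport on the spectrum}\label{sec:transport}

Let $\sigma(I):=\tau(\one_I(H)(v_1^2+v_2^2))$. The goal of this section is the following.

\begin{theorem}\label{thm:channel}
For a.e.\ $E\in\Sigma$, one has $\sigma'(E)>0$.
\end{theorem}

Below, $q$ runs through the denominators of the convergents of $\alpha$. Recall that $\operatorname{dist}(n\alpha,\Z)\geq1/(2q)$ for $0<|n|<q$.

\subsection{An uncertainty principle}

\begin{lemma}\label{lem:uncertainty}
Let $a\in\ell^2(\Z^2)$ be supported in a square $\{r:|r-s|_\infty\leq q\}$, and let $P\in\mathcal M$ be a projection. Then
\begin{align*}
\|Pa\|_2^2\leq15\,q\,\tau(P)\,\|a\|_2^2.
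\end{align*}
\end{lemma}
\begin{proof}
View $a$ as an element of $\mathcal M$. Since $\|Pa\|_2^2=\tau(Paa^*P)\leq\tau(P)\|a\|^2$, it suffices to show $\|a\|^2\leq15q\|a\|_2^2$. After multiplying by $W_{-s}$ we may assume $s=0$.

By \eqref{def:fiber}, $a_\theta(n+d,n)=f_d(\theta+n\alpha)$. Here $f_d$ is a trigonometric polynomial of degree at most $q$, which vanishes for $|d|>q$, and $\sum_d\int|f_d|^2=\|a\|_2^2$. Divide $\Z$ into intervals $\Lambda$ of $q$ sites. For each of them, Lemma \ref{lem:sieve} bounds the Hilbert--Schmidt norm:
\begin{align*}
\|a_\theta\one_\Lambda\|^2\leq\sum_d\sum_{n\in\Lambda}|f_d(\theta+n\alpha)|^2\leq(4q+1)\|a\|_2^2\leq5q\|a\|_2^2.
\end{align*}
Every site is within distance $q$ of at most three intervals $\Lambda$. Hence $\|a_\theta\|^2\leq3\sup_\Lambda\|a_\theta\one_\Lambda\|^2$.
\end{proof}

\begin{lemma}\label{lem:DOS}
If $E\in\Sigma$ and $N'(E)$ exists, then $N'(E)>0$.
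\end{lemma}
\begin{proof}
Choose a unit vector $\psi$ with $\|(H-E)\psi\|\leq1/q$. Let $\varphi(r):=(q-|r_1|)_+(q-|r_2|)_+$, and let $\varphi_s$ be multiplication by $\varphi(\cdot-s)$. A direct computation gives $\|\varphi(\cdot-r)-\varphi\|\leq2|r|q^{-1}\|\varphi\|$ in $\ell^2(\Z^2)$. By Minkowski's inequality,
\begin{align*}
\Big(\sum_s\|[H,\varphi_s]\psi\|^2\Big)^{1/2}\leq\sum_r|h_r|\,\|\varphi(\cdot-r)-\varphi\|\leq\frac{2C_H}q\|\varphi\|.
\end{align*}
Also $\sum_s\|\varphi_s\phi\|^2=\|\varphi\|^2\|\phi\|^2$ for every $\phi$. Hence some $a=\varphi_s\psi\neq0$ satisfies $\|(H-E)a\|_2\leq Cq^{-1}\|a\|_2$, where $C:=1+2C_H$.

Let $I:=[E-2C/q,E+2C/q]$. Then $\|\one_I(H)a\|_2^2\geq\frac34\|a\|_2^2$, and Lemma \ref{lem:uncertainty} gives $N(I)\geq1/(20q)$. Letting $q\to\infty$, we obtain $N'(E)\geq1/(80C)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:channel}}
Let $\sigma_T(I):=\sum_j\tau(\one_I(H)(J_j^T)^2)$. Since $\|(J_j^T)^2-v_j^2\|_2\to0$, these positive measures converge to $\sigma$ in total variation. So there is a sequence $T_k\to\infty$ with $\sigma'_{T_k}(E)\to\sigma'(E)$ for a.e.\ $E$. Fix $E\in\Sigma$ at which this holds, and at which $N$ and all $\sigma_{T_k}$ have finite derivatives. By Lemma \ref{lem:DOS}, $d:=N'(E)>0$.

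Suppose that $\sigma'(E)=0$. Put $t:=1/(300d)$, and fix $T=T_k$ with
\begin{align}\label{eq:choice_T}
\sigma_T'(E)\leq(t/40)^2d.
\end{align}
An integration by parts shows that
\begin{align*}
J_j=J_j^T+i[H,Y_j],\qquad Y_j:=-\frac1T\int_0^T(T-s)J_j(s)\dd s.
\end{align*}
Let $y:=t/q$ and $G:=(H-E-iy)^{-1}$. We will let $q\to\infty$ with $T$ fixed. Since $[X_j,H]$ is bounded, $G$ preserves the domain of $X_j$, and
\begin{align*}
i[X_j,G]=GJ_jG=GJ_j^TG+i(Y_jG-GY_j).
\end{align*}
As $X_je_0=0$, this implies
\begin{align}\label{eq:XG}
\|X_jGe_0\|\leq y^{-1}\|J_j^TG\|_2+2\|Y_j\|\,\|G\|_2.
\end{align}
By \eqref{eq:Fatou},
\begin{align}\label{eq:G_norms}
y\|G\|_2^2\to\pi d,\qquad y\sum_j\|J_j^TG\|_2^2\to\pi\sigma_T'(E).
\end{align}
Combining \eqref{eq:choice_T}, \eqref{eq:XG} and \eqref{eq:G_norms}, we have $\|X_jGe_0\|\leq\frac q{20}\|G\|_2$ for large $q$. Let $a$ be the restriction of the vector $Ge_0$ to $\{|r|_\infty\leq q\}$. Then
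\begin{align*}
\|Ge_0-a\|\leq\tfrac1{10}\|G\|_2,\qquad 0<\|a\|_2\leq\|G\|_2.
\end{align*}

Now let $I:=[E-y,E+y]$ and $P:=\one_I(H)$. One has $N(I)=(2d+o(1))y$, so for large $q$
\begin{align*}
\|PGe_0\|^2\geq\frac{N(I)}{2y^2}=\frac{d+o(1)}y\geq\frac14\|G\|_2^2.
\end{align*}
Hence $\|Pa\|_2\geq\frac25\|a\|_2$. Lemma \ref{lem:uncertainty} yields
\begin{align*}
\frac4{25}\leq15\,qN(I)=30\,td+o(1)=\frac1{10}+o(1),
\end{align*}
which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:transport}}
For every $l\geq0$ we have $(l+1)\tau(H^lJ_j)=i\tau([H^{l+1},X_j])=0$. Hence $\mu_{\R^2}=0$. Let $n_j(E)$ be the $j$-th coordinate of $F_{\{u_j>0\}}(E)$. It is a nonnegative integer by Theorem \ref{thm:current}(a), and
\begin{align*}
\tau\big(\one_I(H)|v_j|\big)=\frac1\pi\int_In_j(E)\dd E.
\end{align*}
Since $v_j^2\leq C_H|v_j|$, Theorem \ref{thm:channel} gives $n_1+n_2\geq1$ a.e.\ on $\Sigma$. This proves the inequality, and in particular that $v=0$ implies $|\Sigma|=0$. Conversely, if $|\Sigma|=0$, then the last display with $I=\Sigma$ gives $v=0$. \qed

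\section{Zero measure spectrum}\label{sec:zero}

\subsection{Proof of Theorem \ref{thm:main}}
We first bound from below the total current of one orbit.

\begin{lemma}\label{lem:orbit}
For $F\in\Z^2\setminus\{0\}$ and $\eps\in\R^2$, one has $\sum_{i=0}^{m-1}|\eps\cdot\rho^iF|\geq2|\eps|_\rho$.
\end{lemma}
\begin{proof}
Equality holds for $F\in\mathcal R$. Give $\R^2$ the $\rho$-invariant Euclidean norm in which $r_*$ has length one. Every other nonzero lattice vector has length at least $\sqrt2$. On the unit circle, the sum is a multiple of $\sum_i|\cos(\phi+2\pi i/m)|$. The ratio of the maximum to the minimum of this function is $\sqrt2$ for $m=4$, and $2/\sqrt3$ for $m=6$. The claim follows by homogeneity.
\end{proof}

Consider the sector
\begin{align*}
\Omega:=\{s\,r_*+s'\rho r_*:\ s>0,\ s'\geq0\}.
\end{align*}
The sets $\rho^i\Omega$, $0\leq i<m$, partition $\R^2\setminus\{0\}$. By \eqref{eq:mu_g}, $F_{\rho^i\Omega}=\rho^iF_\Omega$ a.e. For each $i$ there is a linear functional $\ell_i$ with $u_1^2+u_2^2\leq\ell_i(u)$ for all $u\in\rho^i\Omega$ such that $|u|_\infty\leq C_H$. Therefore
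\begin{align*}
2\pi\sigma'(E)\leq\sum_i\ell_i\big(\rho^iF_\Omega(E)\big)\qquad\text{for a.e.\ }E.
\end{align*}
By Theorems \ref{thm:channel} and \ref{thm:current}(a), $F_\Omega(E)\in\Z^2\setminus\{0\}$ for a.e.\ $E\in\Sigma$.

Apply Theorem \ref{thm:current}(b) to the sets $\rho^i\Omega$ and to each of the countably many primitive vectors $\xi$. Together with Lemma \ref{lem:orbit}, it shows that for a.e.\ $E\in\Sigma$,
\begin{align}\label{eq:final}
2|\eps|_\rho\leq\sum_i|\eps\cdot\rho^iF_\Omega(E)|\leq2\,\eps\cdot\kappa(E,\eps)
\end{align}
whenever $\eps=t\xi$, $t>0$, $|\eps|_\infty<\eta$, and $H^\eps-E$ is invertible.

Now let $E\in\mathcal E$. By Lemma \ref{lem:index}, both invertibility and \eqref{eq:threshold} persist under small changes of $\eps$. So they hold for some $\eps=t\xi$ with $\xi$ primitive and $t>0$. This is incompatible with \eqref{eq:final}, and hence $|\Sigma\cap\mathcal E|=0$.

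Finally, suppose that $E\in\mathcal E$ is an isolated point of $\Sigma$. Let $g$ be associated with $\xi$ as in Section \ref{sec:basis}. The projection $P:=\one_{\{E\}}(H_g)$ is nonzero. By \eqref{eq:cov}, $\int\tr P_\theta\dd\theta=\sum_{n\in\Z}\tau(P)=\infty$. But $\tr P_\theta\leq2\xi\cdot\kappa(E,t\xi)$ by Theorem \ref{thm:count}, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:explicit}}
Since $\rho^{m/2}=-1$, the coefficients are even and real. After an affine change of energy, $h_0=0$ and $h_r=1$ on $\mathcal R$. We take $\eta=2$ and show that $\Sigma\subset\mathcal E$.

Let $\sum'$ denote summation over $r\notin\mathcal R\cup\{0\}$. For such $r$ one has $|r|\geq2$. Thus \eqref{eq:explicit} gives $|E|\leq m+0.02$ on $\Sigma$, and for $|\eps|_\infty<2$,
\begin{align*}
{\sum}'|h_r|e^{\eps\cdot r}={\sum}'|h_r|\cosh(\eps\cdot r)\leq{\sum}'|h_r|\cosh(2|r|)\leq0.51.
\end{align*}

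For $m=4$ take $\eps=(\log7,\frac1{10})$. The coefficient of $W_{(1,0)}$ in $H^\eps-E$ is $7$. The absolute values of the other coefficients sum to at most
\begin{align*}
\tfrac17+2\cosh\tfrac1{10}+4.02+0.51<7.
\end{align*}
By Lemma \ref{lem:index}, $H^\eps-E$ is invertible and $\kappa=(1,0)$. Hence $\eps\cdot\kappa=\log7<|\eps|_\rho$.

For $m=6$ take $\eps=(\frac32,\frac32)$. The coefficient of $W_{(1,1)}$ is $e^3>20$, and the others sum to at most
\begin{align*}
4\cosh\tfrac32+e^{-3}+6.02+0.51<17.
\end{align*}
Hence $\kappa=(1,1)$ and $\eps\cdot\kappa=3<6=|\eps|_\rho$.

In both cases Theorem \ref{thm:main} shows that the compact set $\Sigma$ has measure zero and no isolated points. \qed

\subsection{Proof of Corollary \ref{cor:stable}}
The fibers of $H_0$ are critical almost Mathieu operators. Let $E$ lie in the spectrum of $H_0$. The Lyapunov exponent vanishes at $E$ by \cite{BJ}. By unique ergodicity \cite{Fur}, the transfer matrices then grow subexponentially, uniformly in $\theta$.

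The matrix $(H_0)_\theta-E$ is a shift times a unipotent triangular matrix. So it has a formal two-sided inverse $g_\theta(l,n)$, supported in $l<n$, whose entries are entries of transfer matrices. For every $t>0$, the kernel $e^{t(l-n)}g_\theta(l,n)$ is therefore a bounded inverse of $(H_0^{(t,0)})_\theta-E$, uniformly in $\theta$. By Lemma \ref{lem:index}, $\kappa(E,(t,0))=(1,0)$ for large $t$, and hence for all $t>0$.

Take $t=\eta/2$. The spectrum of $H_0$ is compact, and $\Sigma$ lies within $\|H-H_0\|$ of it. So for small $\delta,s>0$ and all $E\in\Sigma$, the operator $H^{(t,s)}-E$ is invertible with $\kappa=(1,0)$. Condition \eqref{eq:threshold} now reads $t<t+s$, and Theorem \ref{thm:main} applies. \qed

\section{Landau bands}\label{sec:Landau}

We prove Theorem \ref{thm:Landau} by the standard reduction to one Landau level, compare \cite{Bel,HSj1}. We keep track of the decay of the coefficients and of the symmetry.

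Split the position as $x=\zeta+R$, where $\zeta$ is the cyclotron coordinate and $R$ is the guiding center. These are two commuting canonical pairs, with commutators $\pm i/B$. They give a factorization $L^2(\R^2)\cong\ell^2(\N_0)\otimes L^2(\R)$, in which
\begin{align*}
\mathcal H_0:=(-i\nabla-A)^2=B(2\mathcal N+1)\otimes1,\qquad V=\sum_rV_r\,D(k_r)\otimes\widetilde W_r.
\end{align*}
Here $\mathcal N$ is the number operator, $D(k):=e^{ik\cdot\zeta}$, and $\widetilde W_r:=e^{ik_r\cdot R}$. The $n$-th diagonal entry of $D(k)$ is $e^{-\|k\|^2/4B}\mathcal L_n(\|k\|^2/2B)$. For $\phi=2\pi/m$ with the appropriate sign, $e^{i\phi\mathcal N}D(k_r)e^{-i\phi\mathcal N}=D(k_{\rho r})$.

The $\widetilde W_r$ obey the same relations as the $W_r$, with $\alpha=\pm2\pi/B$. For irrational $\alpha$ the $C^*$-algebra defined by these relations is simple. Hence $\sum h_r\widetilde W_r$ and $\sum h_rW_r$ have the same spectrum.

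Let $\mathcal B$ be the Banach $*$-algebra of series $\sum_rb_r\otimes\widetilde W_r$, with $b_r$ bounded on $\ell^2(\N_0)$ and norm $\sum_r\|b_r\|e^{2|r|}$. The norm of $V$ in $\mathcal B$ is $\|V\|_*$. The map
\begin{align*}
\beta:\ \sum_rb_r\otimes\widetilde W_r\ \longmapsto\ \sum_re^{i\phi\mathcal N}b_re^{-i\phi\mathcal N}\otimes\widetilde W_{\rho r}
\end{align*}
is an isometric $*$-automorphism of $\mathcal B$. It fixes $V$ and the resolvent of $\mathcal H_0$.

Put $E_n:=(2n+1)B$ and $s:=|\lambda|\|V\|_*/B$. Since $\gamma\leq\|V\|_*$, we have $s\leq c$. On the circle $|z-E_n|=B$, the resolvent of $\mathcal H_0$ has norm at most $1/B$. So for small $c$, the Neumann series for $(z-\mathcal H)^{-1}$ converges in $\mathcal B$. Let $P$ and $P_0$ be the Riesz projections of $\mathcal H$ and $\mathcal H_0$ for this circle. Integrating the series against $1$ and against $z-E_n$ gives
\begin{align*}
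P=P_0+O(s),\qquad(\mathcal H-E_n)P=\lambda P_0VP_0+O(Bs^2).
\end{align*}
All error terms are measured in $\mathcal B$, with absolute constants.

Define $U:=P(P_0PP_0)^{-1/2}=P_0+O(s)$, where the inverse square root is given by the binomial series in $P_0\mathcal BP_0$. Since $\|P-P_0\|<1$, the operator $U$ maps the range of $P_0$ isometrically onto the range of $P$. The algebra $P_0\mathcal BP_0$ consists of the scalar series in the $\widetilde W_r$, so
\begin{align*}
U^*(\mathcal H-E_n)PU=\sum_rh_r\widetilde W_r,\qquad \sum_r|h_r-\lambda c_r|e^{2|r|}\leq CBs^2,
\end{align*}
with $c_r$ as in \eqref{def:gamma}. This operator is self-adjoint. It is fixed by $\beta$, because $P$, $P_0$ and $(\mathcal H-E_n)P$ are. Hence $h_{\rho r}=h_r$. Moreover,
\begin{align*}
|h_{r_*}|-\sum_{r\notin\mathcal R\cup\{0\}}|h_r|e^{2|r|}\geq|\lambda|\gamma-\frac{C\lambda^2\|V\|_*^2}B\geq(1-Cc)|\lambda|\gamma>0
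\end{align*}
if $c$ is small. Thus Theorem \ref{thm:explicit} applies to $H=\sum h_rW_r$. The $n$-th Landau band equals $E_n+\Sigma$, and the theorem follows. \qed

\end{document}
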